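\documentclass[reqno,11pt]{amsart}
\usepackage{esint,amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\e}{\varepsilon}
\newcommand{\dd}{\mathsf{d}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Spectral homogenization with random holes]{A sharp threshold for spectral homogenization in randomly perforated domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Dirichlet Laplacian in a bounded domain perforated by a Poisson cloud of balls with spacing $\e$ and radius $\e\eta$. In dimensions $d\ge5$ we find the exact threshold, in terms of $\eta^{d-2}|\log\e|^{2/d}$, for the two-term expansion of the eigenvalues known for periodic holes. Below the threshold the expansion holds and the eigenfunctions homogenize. Above it the expansion fails and the eigenfunctions concentrate on a set of vanishing measure. For $d=4$ we find the order of the threshold. The proof rests on uniform H\"older estimates for a degenerate elliptic equation whose weight is a random ground state.
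\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the eigenvalue problem
\begin{equation}\label{evp}
-\Delta\psi_\e=\lambda_\e\psi_\e\quad\text{in }\Omega_\e,\qquad \psi_\e=0\quad\text{on }\partial\Omega_\e,
\end{equation}
in a domain $\Omega_\e$ with many small holes. For periodic holes, Vanninathan \cite{V} showed that the low eigenvalues are those of a homogenized operator, shifted by one large constant. We ask when this remains true if the holes are placed at random.

Let $\Omega\subset\R^d$, $d\ge4$, be a bounded Lipschitz domain and $\mathcal P$ a Poisson point process in $\R^d$ of intensity one. For $0<\e<1$ and $\eta=\eta(\e)\in(0,1]$, set
\[
\Omega_\e=\Omega\setminus\bigcup_{x\in\mathcal P}\overline B(\e x,\e\eta).
\]
Let $\lambda_\e^k$ be the $k$th eigenvalue of \eqref{evp} and $\psi_\e^k$ the corresponding orthonormal eigenfunctions, extended by zero. Let $\mu^k$ be the $k$th Dirichlet eigenvalue of $-\Delta$ in $\Omega$ and $E^k$ its eigenspace.

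The relevant parameter is
\[
\beta_\e=c_d\,\eta^{d-2}|\log\e|^{2/d},
\]
where $c_d=(d-2)|\mathbb S^{d-1}|$ is the capacity of the unit ball. To define its critical value, put $j(t)=t\log t-t+1$ and $I(g)=\int_{\R^d}j(g)$ for $g\ge0$, and let
\begin{equation}\label{J}
J(a)=\sup\Big\{\int(1-g)u^2:\ I(g)\le a,\ u\in C_0^\infty(\R^d),\ \int|\nabla u|^2=1\Big\},\qquad \beta_c=\frac1{J(d)}.
\end{equation}
We check in the Appendix that $0<\beta_c<\infty$, and that $\beta_c=2\pi/\sqrt3$ if $d=4$.

Our main results describe the two sides of this value.

\begin{theorem}\label{main1}
There are deterministic numbers $\Lambda_\e$ for which the errors
\[
\mathrm{err}_\e^k=|\lambda_\e^k-\Lambda_\e-\mu^k|+\dist_{L^2(\Omega)}(\psi_\e^k,E^k)
\]
behave as follows when $\e\to0$.
\begin{itemize}
\item[(i)] If $d\ge5$ and $\limsup\beta_\e<\beta_c$, then $\mathrm{err}_\e^k\to0$ in probability for every $k$.
\item[(ii)] If $d=4$, then for every $k$ and $\gamma>0$ there is $\beta_0>0$ such that $\PP(\mathrm{err}_\e^k>\gamma)\to0$ whenever $\limsup\beta_\e<\beta_0$. In particular, $\mathrm{err}^k_\e\to0$ in probability if $\beta_\e\to0$.
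\end{itemize}
\end{theorem}

\begin{theorem}\label{main2}
Let $d\ge4$ and $\beta_\e\to\beta\in(\beta_c,\infty]$.
\begin{itemize}
\item[(i)] There are $c>0$ and random sets $S_\e$ such that, with probability tending to one,
\[
|S_\e|\le\e^c\quad\text{and}\quad\int_{\Omega\setminus S_\e}|\psi_\e^k|^2\le e^{-c|\log\e|^2}\quad\text{for all }k\le\e^{-c}.
\]
\item[(ii)] There are no deterministic $\Lambda_\e$ such that $\lambda_\e^k-\Lambda_\e\to\mu^k$ in probability for both $k=1$ and $k=2$.
\end{itemize}
\end{theorem}

For $d\ge5$ these theorems leave out only the point $\beta_c$. If $\beta_\e\to\beta\in(0,\beta_c)$, the proof also gives $\Lambda_\e\sim\beta\e^{-2}|\log\e|^{-2/d}$, so the expansion has relative precision nearly $\e^2$. For $d=4$ we obtain the order of the threshold, but we do not describe the limit for a fixed $\beta\in(0,\beta_c]$. We do not treat $d\le3$. There the fluctuations of the capacity in a cube of side $\ell$, of order $\ell^{-d/2}$ per unit volume, decay more slowly than the kinetic energy $\ell^{-2}$, and the problem is of a different nature.

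In the periodic case the error in Vanninathan's expansion was estimated by Oleinik, Shamaev and Yosifian \cite{OSY}. That theory divides the eigenfunctions by the ground state $\phi$ of the perforated cell, which leads to the degenerate operator $-\mathrm{div}(\phi^2\nabla)$. Shen and Zhuge proved uniform Lipschitz and $W^{1,p}$ estimates for this operator in \cite{SZ1}, which is our starting point. They studied the spectral problem for small periodic holes in \cite{SZ2}.

For random holes the classical setting is the crushed ice regime $\eta^{d-2}\approx\e^2$, in which $\Lambda_\e$ is bounded. See \cite{Kac,RT} for the limit and \cite{FOT,BF} for fluctuations. Source problems with larger holes are treated in \cite{Gi,Sa}. At the other end, for fixed $\eta$, the low spectrum is created by rare clearings \cite{Sz}. The closest work to ours is that of Merkl and W\"uthrich \cite{MW1,MW2}. For a soft Poisson potential with the same logarithmic scaling, they found a phase transition in the leading order of the first eigenvalue when $d\ge4$; see \cite{BBH} for a related annealed problem. The variational nature of the threshold, and the mechanism behind Theorem \ref{main2}, go back to their work. Leading order asymptotics do not see the spectral gaps or the eigenfunctions. The main new point here is that homogenization holds throughout the subcritical phase.

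The proof of Theorem \ref{main1} uses the ground state $\phi$ of a perforated torus containing $\Omega$. We show that $\phi$ is close to a constant in the mean on every large cube. At the scale $\e|\log\e|^{1/d}$ the holes act as a potential, as in Cioranescu and Murat \cite{CM}, and the condition $\beta<\beta_c$ gives a Liouville theorem for the limit equation. At larger scales the argument is a bootstrap. If $\phi$ is flat, the compactness method of Avellaneda and Lin \cite{AL} gives H\"older estimates for $-\mathrm{div}(\phi^2\nabla)$. These bound the effect of one hole on $\phi$, and concentration then shows that $\phi$ is even flatter. Deriving concentration from regularity follows Gloria and Otto \cite{GO}, but here the coefficient of the equation is itself the unknown. We close the loop by continuity in the intensity, as is done in the lace expansion \cite{Sl}. The holes may overlap and enclose cavities, so $\phi$ need not be comparable to a distance function, as it is in \cite{SZ1}.

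Section \ref{s2} contains the weighted inequalities, and Section \ref{s3} treats the ground state at small scales. In Section \ref{s4} we prove the H\"older estimate and bound the effect of one hole. Theorems \ref{main1} and \ref{main2} are proved in Sections \ref{s5} and \ref{s6}. The Appendix collects the facts about $J$ and about Poisson processes that we use.

\section{Inequalities weighted by the ground state}\label{s2}

Put $n=|\log\e|$ and dilate by $R=\e^{-1}n^{-1/d}$. The eigenvalues are divided by $R^2$, the centers have intensity $n$, and the radius $r$ of the holes satisfies
\[
c_dr^{d-2}=b/n,\qquad b:=\beta_\e.
\]
In Sections \ref{s2}--\ref{s5} we fix $\beta<\beta_c$, with $\beta=1$ if $d=4$. We assume that $b\le\beta$ and that $n$ is large. Constants may depend on $d$ and $\beta$, but not on $b$ or $n$.

Let $L$ be the least power of two with $R\Omega\subset(-L/4,L/4)^d$, and let $\T=\R^d/L\Z^d$. In these sections a \emph{cube} is a set $Q_\ell(z)=z+[-\ell/2,\ell/2)^d\subset\T$ with $z\in\Z^d$ and $\ell\in\{2,4,8,\dots,L\}$. We write $[u]_Q=\fint_Qu$ and $2^*=2d/(d-2)$.

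For a finite set $\omega\subset\T$ let $D=\T\setminus\bigcup_{x\in\omega}\overline B(x,r)$ and $V=H^1_0(D)\subset H^1(\T)$. Let $\lambda$ be the first Dirichlet eigenvalue of $D$ and $\phi\ge0$ a corresponding eigenfunction. Put
\[
q(u,w)=\int(\nabla u\cdot\nabla w-\lambda uw),\qquad q(u)=q(u,u),\qquad \Phi=\vartheta*\phi,
\]
where $\vartheta\ge0$ is a fixed mollifier, supported in $B(0,1)$ and positive on $\overline B(0,1/2)$. Our only geometric assumption in this section is that, for a large constant $C_0=C_0(d)$,
\begin{equation}\label{H}
\text{every cube of side $2$ contains at most $C_0n$ points of $\omega$.}
\end{equation}

Let $\zeta_x$ be a smooth cutoff that vanishes near $\overline B(x,r)$, equals one outside $B(x,2r)$, and satisfies $|\nabla^i\zeta_x|\le Cr^{-i}$ for $i=1,2$. The function $\zeta=\min_{x\in\omega}\zeta_x$ has energy at most $Cb$ in each cube of side $2$. Hence $\lambda\le Cb$. If $U\in V$ solves $-\Delta U=\lambda U+f$ in $D$, then $-\Delta|U|\le\lambda|U|+|f|$ across the holes, so that
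\begin{equation}\label{sub}
\sup_{B(x,1)}|U|\le C\int_{B(x,3/2)}|U|+C\sup_{B(x,3/2)}|f|.
\end{equation}
The same holds for the pair $Q_2(z)\subset Q_4(z)$. If $U\ge0$ and $f=0$, then $\nu=\Delta U+\lambda U$ is a nonnegative measure carried by the holes. Testing it with $1-\zeta_x$ gives
\begin{equation}\label{flux}
\nu(\overline B(x,r))\le C\frac bn\sup_{B(x,2r)}U.
\end{equation}

\begin{lemma}\label{harnack}
Assume \eqref{H}. One component $D_0$ of $D$ fills every cube of side $8$ up to measure $o(1)$. The function $\phi$ is positive in $D_0$, vanishes elsewhere, and is unique up to a factor. Moreover, $\sup_{B(x,t)}\phi\le C_t\Phi(x)$ for all $x$ and $t$.
\end{lemma}

\begin{proof}
Let $Q=Q_8(z)$. The pairs $(x,y)\in Q^2$ for which the segment $[x,y]$ meets a given ball of radius $2r$ have measure at most $Cr^{d-1}$. Since $nr^{d-1}\to0$, we have $\zeta=1$ on $[x,y]$ for all pairs outside a set of measure $o(1)$. So one component nearly fills $Q$, and it is the same for neighboring cubes. By the Sobolev--Poincar\'e and H\"older inequalities in each cube,
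\begin{equation}\label{cavity}
\int u^2\le o(1)\int|\nabla u|^2\qquad\text{for }u\in H_0^1(D\setminus D_0).
\end{equation}
As $\lambda\le C$, the function $\phi$ is the ground state of $D_0$.

Test the equation for $\phi$ with $w^2\zeta^2/\phi$ in $D_0$, where $w$ is a cutoff equal to one on $Q$. This gives $\int_{Q\cap D_0}\zeta^2|\nabla\log\phi|^2\le4\int|\nabla(w\zeta)|^2\le C$. Recall that $\int_Q\int_Q\int_{[x,y]}|F|\le C\int_Q|F|$. Given $\gamma>0$ and $F\in L^2(Q)$, for $n\ge n(\gamma)$ we can therefore find $y\in Q$ and $E\subset Q$ with $|Q\setminus E|\le\gamma$ such that
\begin{equation}\label{segment}
[x,y]\subset D_0,\qquad\int_{[x,y]}|\nabla\log\phi|\le C_\gamma,\qquad\int_{[x,y]}|F|\le C_\gamma\|F\|_{L^2(Q)}\qquad(x\in E).
\end{equation}

Let $m_z$ be the median of $\phi$ on $Q_8(z)$. For $\gamma\le1$ we have $C_\gamma^{-1}m_z\le\phi\le C_\gamma m_z$ on $E$. One fixed small $\gamma$ shows that neighboring medians are comparable, and that $\Phi\ge cm_z$ on $Q_2(z)$. For arbitrary $\gamma$, \eqref{sub} gives
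\[
\sup_{Q_2(z)}\phi\le C_\gamma m_z+C\gamma\sup_{Q_4(z)}\phi .
\]
Divide by $m_z$, maximize over $z$, and take $\gamma$ small. We get $\sup_{Q_2(z)}\phi\le Cm_z$, and the last assertion follows.
\end{proof}

Define $\nabla_\phi u=\phi\nabla(u/\phi)$ in $D_0$ and $\nabla_\phi u=\nabla u$ elsewhere. The contribution of $D_0$ to $q(u)$ equals $\int_{D_0}|\nabla_\phi u|^2$, first for $u\in C_0^\infty(D)$ and then for $u\in V$ by density. With \eqref{cavity} we obtain
\begin{equation}\label{gst}
\frac12\int|\nabla_\phi u|^2\le q(u)\le\int|\nabla_\phi u|^2.
\end{equation}
Note that $\nabla_\phi\phi=0$ and $\nabla_\phi(wu)=w\nabla_\phi u+u\nabla w$. Since $\int|\nabla(wu)|^2=q(wu)+\lambda\int w^2u^2$, it follows that
\begin{equation}\label{H1}
\|u\|_{H^1(Q_4(z))}\le C\|\nabla_\phi u\|_{L^2(Q_8(z))}+C\|u\|_{L^2(Q_8(z))}.
\end{equation}

\begin{lemma}\label{unit}
Assume \eqref{H}. For $u\in V$ put $v=(\vartheta*u)/\Phi$ and $e(x)=\|u-v(x)\phi\|_{H^1(B(x,1))}$. Then
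\[
\|e\|_{L^2(\T)}+\|\Phi\nabla v\|_{L^2(\T)}+\|u-v\phi\|_{L^2(\T)}\le Cq(u)^{1/2}.
\]
\end{lemma}

\begin{proof}
We may assume $u\in C_0^\infty(D)$. Let $P_z=\min_c\|u-c\phi\|_{L^2(Q_4(z))}$, attained at $c_z$. Apply \eqref{segment} with $F=\nabla_\phi u$, and let $c=u(y)/\phi(y)$. Then $|u-c\phi|\le C_\gamma\|\nabla_\phi u\|_{L^2(Q_8(z))}$ on $E$. Off $E$ we use H\"older's inequality, the Sobolev inequality and \eqref{H1}. Thus
\[
\|u-c\phi\|_{L^2(Q_4(z))}\le C_\gamma\|\nabla_\phi u\|_{L^2(Q_8(z))}+C\gamma^{1/d}\|u-c\phi\|_{L^2(Q_8(z))}.
\]
By Lemma \ref{harnack}, the last norm is at most $C\|u-c\phi\|_{L^2(Q_4(z))}+C\sum_{|z'-z|_\infty\le2}P_{z'}$. Take $\gamma$ small, square, sum over $z$ and absorb. This gives $\sum_zP_z^2\le Cq(u)$. By \eqref{H1}, we also have $\sum_z\|u-c_z\phi\|^2_{H^1(Q_4(z))}\le Cq(u)$.

If $|x-z|_\infty\le1/2$, then $\Phi(x)|v(x)-c_z|\le CP_z$ and $\|\phi\|_{H^1(Q_4(z))}\le C\Phi(x)$. This bounds $e$ and $u-v\phi$. Finally,
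\begin{equation}\label{gradv}
\Phi(x)\nabla v(x)=\big(\vartheta*\nabla(u-v(x)\phi)\big)(x),
\end{equation}
which is bounded by $Ce(x)$.
\end{proof}

We measure the flatness of the weight by
\[
\osc(Q)=\fint_Q\Big|\frac{\phi}{[\phi]_Q}-1\Big|\in[0,2].
\]
A configuration is called \emph{$(\delta,M,K)$-regular} if it has the following three properties: it satisfies \eqref{H}; $\osc(Q)\le\delta$ for all cubes of side at least $M$; and $K^{-1}\le\Phi/[\phi]_Q\le K$ on every cube $Q$ of side at most $M$. Here $M\ge2$ is a power of two.

\begin{lemma}\label{GR}
There is $\delta_d>0$ with the following property. If $\omega$ is $(\delta_d,M,K)$-regular, then for all cubes $Q'\subset Q$, with sides $\ell'\le\ell$,
\begin{gather}
([\phi]_{Q'}/[\phi]_Q)^{\pm1}\le K_1(\ell/\ell')^{1/8},\label{growth}\\
\fint_Q\Big\{(\Phi/[\phi]_Q)^{4d}+(\Phi/[\phi]_Q)^{-4d}\Big\}\le K_1,\label{mom}
\end{gather}
where $K_1$ depends only on $d$ and $K$.
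\end{lemma}

\begin{proof}
Above the scale $M$, passing to a subcube of half the side changes the mean of $\phi$ by a factor between $1-2^d\delta_d$ and $1+2^d\delta_d$. This gives \eqref{growth}.

For \eqref{mom} we argue as in the Gurov--Reshetnyak lemma \cite{GR}. Let $\ell>M$. Consider the maximal dyadic subcubes $Q'$ of side at least $M$ with $|[\phi]_{Q'}/[\phi]_Q-1|>1/3$. They occupy at most $3\delta_d|Q|$, and for each of them the ratio lies in $[1/2,2]$. Repeat the construction inside each $Q'$. After $i$ generations, $(\Phi/[\phi]_Q)^{\pm1}\le2^iK$ outside a set of measure $(3\delta_d)^i|Q|$. Now take $\delta_d$ small.
\end{proof}

For $u\in V$ define
\[
H(u;Q)=\frac1{[\phi]_Q}\min_{c\in\R}\Big(\fint_Q|u-c\phi|^2\Big)^{1/2},\qquad c(u;Q)=\frac{[u]_Q}{[\phi]_Q}.
\]

\begin{theorem}[Poincar\'e inequality and compactness]\label{poincare}
Assume \eqref{H}, and let $Q$ be a cube of side $\ell$ satisfying \eqref{mom}.
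\begin{itemize}
\item[(i)] For $u\in V$ we have $H(u;Q)\le C\ell^{1-d/2}[\phi]_Q^{-1}q(u)^{1/2}$, where $C$ depends on $K_1$.
\item[(ii)] Consider a sequence of such data with $K_1$ fixed, $\ell\to\infty$, $[\phi]_Q=1$, $\osc(Q)\to0$ and $\fint_Qu^2+\ell^{2-d}q(u)\le C$. Rescale $Q$ to the unit cube $Y$. Along a subsequence, $\phi\to1$ and $u\to u_0$ in $L^2(Y)$, and $\ell\nabla_\phi u\rightharpoonup\nabla u_0$ in $L^2(Y)$. Moreover, $\int_Y|\nabla u_0|^2\le\liminf\ell^{2-d}q(u)$.
\end{itemize}
\end{theorem}

\begin{proof}
Let $[\phi]_Q=1$ and use averaged norms on $Q$. Put $\frac1p=\frac12+\frac1{2d}$ and $\frac1{p^*}=\frac12-\frac1{2d}$. With $v$ as in Lemma \ref{unit},
\[
\|\phi(v-[v]_Q)\|_2\le C\|\Phi\|_{2d}\|v-[v]_Q\|_{p^*}\le C\ell\|\nabla v\|_p\le C\ell\|\Phi^{-1}\|_{2d}\|\Phi\nabla v\|_2 .
\]
Together with Lemma \ref{unit}, this proves (i).

In (ii), $\phi$ and $\Phi$ tend to one in measure, and hence in $L^{3d}$ by \eqref{mom}. The rescaled $v$ is bounded in $W^{1,p}(Y)$. Along a subsequence it converges to some $u_0$ in $L^s$ for every $s<p^*$. Thus $v\phi$ and $u$ tend to $u_0$ in $L^2$, and $\ell\Phi\nabla v\to\nabla u_0$ as distributions.

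Fix $x$ and let $w=u-v(x)\phi$. Then $\phi\nabla_\phi u=\phi\nabla w-w\nabla(\phi-1)$. Convolve with $\vartheta$, integrate the last term by parts, and use \eqref{gradv}. This yields
\[
|\vartheta*(\phi\nabla_\phi u)-\Phi\nabla v|(x)\le C\|\phi-1\|_{L^2(B(x,1))}\,e(x).
\]
After multiplication by $\ell$, the right side tends to zero in $L^1_{\rm loc}(Y)$. This identifies the weak limit of $\ell\nabla_\phi u$, which is bounded in $L^2$ by \eqref{gst}. The last assertion follows because $q(u)\ge\int_{D_0}|\nabla_\phi u|^2$ and $\one_{D_0}\to1$ in measure.
\end{proof}

\section{The ground state at small scales}\label{s3}

For the continuity argument we let $\omega$ be a Poisson process on $\T$ of intensity $\tau n$, where $0\le\tau\le1$. Set
\[
h=\lfloor\log n\rfloor^{-1},\qquad\rho=(n\sqrt{\log n})^{-1/d},\qquad m=\lfloor\sqrt{\log\log n}\rfloor .
\]
Note that $r\ll\rho\ll h$. A point of $\omega$ is \emph{crowded} if another point lies within distance $4\rho$ of it. On each cell $P$ of the grid $h\Z^d$ define
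\[
g_\omega=\frac{\#(\omega\cap P)}{nh^d}+1-\tau.
\]
Let $W_z=z+(-m,m)^d$. We denote by $\cA_z(a)$ the event that $Q_2(z)$ contains at most $C_0n$ points, $W_z$ contains at most $n/m$ crowded points, and $\int_{W_z}j(g_\omega)\le a$.

By Lemma \ref{Jlemma} we can fix $a\in(d,d+1)$ with $\beta J(a)<1$. Let $\cA=\bigcap_z\cA_z(a)$. Lemma \ref{LD} shows that $\PP(\cA)\to1$, uniformly in $\tau$.

\begin{lemma}\label{limit}
Consider a sequence with $n\to\infty$, $\omega\in\cA_0(a_n)$ and $(a_n,b,\tau)\to(a_*,b_*,\tau_*)$. Let $u_n\ge0$ be locally uniformly bounded $H^1_{\rm loc}$ functions in an open set $O\subset\R^d$. Suppose that they vanish on the holes and solve $-\Delta u_n=\lambda_nu_n$ off the holes, where $\lambda_n\to\lambda_*$. Then a subsequence converges in $L^2_{\rm loc}(O)$, and weakly in $H^1_{\rm loc}(O)$, to a solution of
\[
-\Delta u+b_*(g-1)u=(\lambda_*-b_*\tau_*)u,\qquad\text{where }I(g)\le a_*.
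\]
\end{lemma}

\begin{proof}
Caccioppoli's inequality bounds $u_n$ in $H^1_{\rm loc}$. The functions $g_\omega$ are locally uniformly integrable. We may thus assume $g_\omega\rightharpoonup g$ in $L^1_{\rm loc}$, and $I(g)\le a_*$ by convexity. It remains to find the limit of $\nu_n=\Delta u_n+\lambda_nu_n$.

By \eqref{flux}, the crowded holes locally carry mass $O(1/m)$. If $x$ is not crowded and its hole carries mass $\nu_x$, the mean of $u_n$ over $\partial B(x,t)$ is
\[
c_d^{-1}\nu_x(r^{2-d}-t^{2-d})+O(t^2),\qquad r\le t\le\rho.
\]
Hence $\nu_x=\frac bn\big(\fint_{B(x,\rho)}u_n+o(1)\big)$. Replace each of these averages by the average over the cell containing $x$. The balls $B(x,\rho)$ are disjoint, so by Poincar\'e's inequality the total error on a compact set is at most $Ch/(n\rho^d)\to0$. Therefore $\nu_n-b(g_\omega-1+\tau)u_n\to0$ as distributions. Finally, $g_\omega u_n\rightharpoonup gu$, since $u_n$ is bounded and converges in measure.
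\end{proof}

The next lemma is the only place where the condition $\beta<\beta_c$ is used.

\begin{lemma}\label{liouville}
Let $d\ge5$ and $W=b_*(g-1)$, where $0\le b_*\le\beta$ and $I(g)\le a$. Let $0\le u\in H^1_{\rm loc}$ solve $-\Delta u+Wu=\kappa u$ in $\R^d$. Assume that, for some $A$ and all $t\ge1$,
\[
\sup_{B(0,t)}u\le At^{1/4},\qquad\fint_{B(0,t)}u\ge A^{-1}t^{-1/8}.
\]
Then $\kappa=0$. After multiplying $u$ by a constant, we have $u\le C$ and $\fint_{B(x,t)}|u-1|\le Ct^{-1/2}$ for all $x$ and all $t\ge1$. The constant $C$ does not depend on $A$.
\end{lemma}

\begin{proof}
Since $j(t)\ge c\min\{|t-1|,|t-1|^2\}$, the potential $W$ is bounded in $L^1+L^2$, and $W_-$ is bounded in $L^2\cap L^\infty$. Testing with a cutoff at scale $t$ gives $|\kappa|t^{d-1/8}\le C_A(t^{d-2}+t^{d/2})t^{1/4}$. So $\kappa=0$.

Let $G=(-\Delta)^{-1}$. Because $d\ge5$,
\[
\fint_{B(0,t)}G(|W|u)\le C\int(t+|y|)^{2-d}|W|u\,dy\le C_At^{-1/4}.
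\]
The harmonic function $u+G(Wu)$ is sublinear, hence constant. The lower bound on $u$ shows that the constant is positive, and we normalize it to one. Thus $u\le1+G(W_-u)$. Since $W_-\in L^2\cap L^\infty$, the function $GW_-$ tends to zero at infinity. It follows that $S(t)=\sup_{B(0,t)}u$ satisfies $S(t)\le C'+\frac14S(2t)$ for some $C'$. As $S(t)\le At^{1/4}$, iteration shows that $u$ is bounded. Consequently $\limsup_{|x|\to\infty}u\le1$.

To get a uniform bound, write $W_-=W_1+W_2$ with $W_1=W_-\one_{\{W_-\le\gamma\}}$. For any $t$ we have $GW_1\le C\gamma t^2+Ct^{2-d/2}$, so we can fix $\gamma$ with $GW_1\le1/2$. A Neumann series gives a solution of $-\Delta u_1=W_1u_1$ with $1\le u_1\le2$. Then $(-\Delta+W)(u-2u_1)\le4W_2$, and $w=(u-2u_1)_+$ has compact support. By \eqref{J},
\[
(1-\beta J(a))\int|\nabla w|^2\le\int(|\nabla w|^2+Ww^2)\le4\int W_2w\le C\|w\|_{2^*}.
\]
In the last step we used $W_2\le\beta$ and $|\{W_2\ne0\}|\le C\gamma^{-2}$. Hence $\|w\|_{2^*}\le C$. Since $u\le4+w$ and $-\Delta u\le\beta u$, we get $u\le C$. Finally $|u-1|\le CG|W|$, and the mean of $G|W|$ over $B(x,t)$ is at most $Ct^{2-d/2}$.
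\end{proof}

\begin{theorem}\label{small}
There is $K=K(d,\beta)$ such that the following holds uniformly in $\tau$.
\begin{itemize}
\item[(i)] Let $d\ge5$, let $M'\ge2$ be a power of two, and let $n\ge n(M')$. Suppose that $\omega\in\cA$ and that $\osc\le\delta_d$ on all cubes of side at least $M'$. Then $|\lambda-b\tau|\le1/M'$, and every cube $Q$ of side $\ell\le M'$ satisfies
\[
\osc(Q)\le K\ell^{-1/2},\qquad K^{-1}\le\Phi/[\phi]_Q\le K\quad\text{on }Q.
\]
\item[(ii)] Let $d=4$ and $\gamma>0$. If $b\le b(\gamma)$, $n\ge n(\gamma)$ and \eqref{H} holds, then every cube $Q$ of side $2$ satisfies $\osc(Q)\le\gamma$ and $K^{-1}\le\Phi/[\phi]_Q\le K$ on $Q$.
\end{itemize}
\end{theorem}

\begin{proof}
Take a sequence of counterexamples with $n\to\infty$. Center the offending cube at the origin and normalize $\Phi(0)=1$. By Lemma \ref{harnack}, $\phi$ is locally bounded. A subsequence converges in $L^2_{\rm loc}(\R^d)$ to some $u\ne0$.

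In case (i), Lemma \ref{harnack} shows that $\omega$ is $(\delta_d,M',C(M'))$-regular. By \eqref{growth} and Lemma \ref{limit}, the limit $u$ satisfies the hypotheses of Lemma \ref{liouville} with $A=A(M')$. Hence $\lambda-b\tau\to0$. After normalization, $u\le C$ and $\fint_{B(x,t_0)}u\ge1/2$ for all $x$, where $C$ and $t_0$ do not depend on $M'$. Lemma \ref{harnack} passes to the limit and gives $\vartheta*u\ge c$. So $u$ satisfies the asserted bounds with a constant independent of $M'$. Any larger $K$ gives a contradiction.

In case (ii), the bounds on $\Phi$ follow from Lemma \ref{harnack}. For the bound on $\osc$ we may assume that $b\to0$ along the sequence. By \eqref{flux}, $\Delta\phi$ has mass $O(b)$ on bounded sets. So $u$ is a nonnegative entire harmonic function, and is constant.
\end{proof}

\section{H\"older estimates}\label{s4}

Let $K$ be given by Theorem \ref{small} and $K_1$ by Lemma \ref{GR}. We study solutions $U\in V$ of
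\begin{equation}\label{eq}
-\Delta U-\lambda U=f.
\end{equation}
In $D_0$ this is the degenerate equation $-\mathrm{div}(\phi^2\nabla(U/\phi))=\phi f$ considered in \cite{SZ1}.

\subsection{Excess decay}

\begin{lemma}\label{step}
There are a dyadic $\theta\in(0,1/4)$ and constants $\delta_0\in(0,\delta_d]$, $\ell_0$ and $C$ with the following property. Assume \eqref{H}. Let $Q=Q_\ell(z)$ satisfy \eqref{mom}, $\ell\ge\ell_0$ and $\osc(Q)\le\delta_0$. If $U\in V$ solves \eqref{eq} in $Q\cap D$, then
\[
H(U;Q_{\theta\ell}(z))\le\theta^{1/2}H(U;Q)+C\ell^2[\phi]_Q^{-1}\|f\|_{L^\infty(Q)}.
\]
\end{lemma}

\begin{proof}
Otherwise there are counterexamples with $\ell\to\infty$, $\osc(Q)\to0$ and $C\to\infty$. Subtract a multiple of $\phi$ and normalize so that $[\phi]_Q=1$ and $\fint_QU^2=H(U;Q)^2=1$. The left side stays bounded, so $\ell^2\|f\|_{L^\infty(Q)}\to0$. For $w\in C_0^\infty(Q)$ we have
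\[
q(wU)=\int|\nabla w|^2U^2+\int fw^2U,\qquad\int\phi\nabla_\phi U\cdot\nabla w=\int f\phi w.
\]
The first identity lets us apply Theorem \ref{poincare} (ii) to $wU$, for a cutoff $w$ equal to one on $Q_{\ell/2}(z)$. By the second, the limit is harmonic in $\frac12Y$. Its $L^2$ norm is at most one. So $\limsup H(U;Q_{\theta\ell}(z))\le C_d\theta$, which is a contradiction if $C_d\theta<\theta^{1/2}$.
\end{proof}

For the rest of this section $\omega$ is $(\delta_0,M,K)$-regular, and constants may depend on $M$. By \eqref{growth}, if $Q'\subset Q$ have comparable sides, then
\begin{equation}\label{chain}
|c(u;Q')-c(u;Q)|+H(u;Q')\le CH(u;Q).
\end{equation}

\begin{theorem}\label{holder}
Let $U\in V$ solve \eqref{eq} in $Q\cap D$, where $Q=Q_\ell(z)$ and $\ell\ge4$. Put $N=H(U;Q)+\ell^2[\phi]_Q^{-1}\|f\|_{L^\infty(Q)}$. Then, for $2\le s\le\ell$ and $|x-z|_\infty\le1/2$,
\begin{equation}\label{hol}
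H(U;Q_s(z))\le C(s/\ell)^{1/2}N,\qquad\sup_{B(x,1)}|U|\le C\Phi(x)\big(|c(U;Q)|+N\big).
\end{equation}
\end{theorem}

\begin{proof}
Iterate Lemma \ref{step} down to the scale $\max\{M,\ell_0\}$, and use \eqref{chain} below it. By \eqref{growth}, the source term at scale $t$ is at most $C(t/\ell)^{15/8}N$. This gives the first estimate. Summing it over $s$, we get $|c(U;Q_4(z))-c(U;Q)|\le CN$. The second estimate now follows from \eqref{sub}.
\end{proof}

Fix a cube $Q=Q_\ell(z)$. For $x\in\T$ let $t(x)$ be the least dyadic $t\ge\ell$ with $x\in Q_t(z)$. Set
\[
\Gamma(t)=[\phi]_{Q_t(z)}^{-2}\,t^{2-d}(\ell/t)^{1/2},\qquad k_Q(x)=\Phi(x)^2\,\Gamma(t(x)).
\]
By \eqref{growth}, $\sum_{t'\ge t}\Gamma(t')\le C\Gamma(t)$. Here and below, sums over scales are dyadic. The next lemma is proved by a duality argument of the kind used in \cite{BGO}.

\begin{lemma}\label{dipole}
Let $f$ be supported in $Q$, with $|f|\le(\int_Q\phi)^{-1}$ and $\int f\phi=0$. Then \eqref{eq} has a solution $U\in V$ in $D$ such that $\sup_{B(x,1)}|U|\le C\Phi(x)\Gamma(t(x))$ for all $x$.
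\end{lemma}

\begin{proof}
Let $F\in L^2$ be supported in a cube of side $s$, with $\int F\phi=0$. By Theorem \ref{poincare} (i), equation \eqref{eq} with right side $F$ has a solution $U_F$, unique up to multiples of $\phi$, and $q(U_F)^{1/2}\le Cs\|F\|_2$. Hence
\begin{equation}\label{energy}
H(U_F;Q')\le Cs^{2-d/2}[\phi]_{Q'}^{-1}\|F\|_2
\end{equation}
for every cube $Q'$ of side comparable to $s$. Let $U=U_f$.

For $z'\in\Z^d$ let $P(z')=Q_s(z')$, where $s$ is the largest power of two not exceeding $\max\{4,(\ell+|z'-z|_\infty)/8\}$. We claim that
\begin{equation}\label{whitney}
H(U;P(z'))\le C\Gamma(t(z')).
\end{equation}
If $|z'-z|_\infty\le32\ell$, this is \eqref{energy} with $F=f$. Otherwise $s\ge\ell$, and $P(z')$ is disjoint from $Q_s(z)$. For $F$ as above and supported in $P(z')$, Theorem \ref{holder} and \eqref{energy} give
\[
\Big|\int UF\Big|=\Big|\int fU_F\Big|\le H(U_F;Q)\le C(\ell/s)^{1/2}s^{2-d/2}[\phi]_{Q_s(z)}^{-1}\|F\|_2.
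\]
This proves \eqref{whitney} by duality.

Let $z^*$ be the point of $\T$ opposite to $z$, and normalize $U$ by $c(U;P(z^*))=0$. Moving away from $z$, we can join $P(z')$ to $P(z^*)$ by a chain of cubes of the same family. The chain has boundedly many cubes of each size, and consecutive cubes share a cube of comparable size. By \eqref{chain} and \eqref{whitney}, $|c(U;P(z'))|\le C\Gamma(t(z'))$. Now apply the second estimate of \eqref{hol} in $P(z')$.
\end{proof}

\subsection{Adding or removing a hole}

Let $\widetilde k_z=\sum_sk_{Q_s(z)}$. If $t$ is the least side with $x\in Q_t(z)$, then $\widetilde k_z(x)\le C\Phi(x)^2[\phi]_{Q_t(z)}^{-2}t^{2-d}$. From \eqref{growth}, \eqref{mom} and $\log L\le Cn$ we obtain
\begin{equation}\label{k}
k_Q\le C\ell^{9/4-d}\le C\ell^{2-d/2},\qquad\int k_Q^2\le C\ell^{4-d},\qquad
\int\widetilde k_z^2\le\begin{cases}Cn,&d=4,\\ C,&d\ge5.\end{cases}
\end{equation}

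\begin{theorem}\label{onehole}
Let $\omega'$ satisfy \eqref{H} and be obtained from $\omega$ by adding or removing a point $x$. Let $\phi'$ and $\lambda'$ be its ground state and eigenvalue. Then, for every cube $Q=Q_\ell(z)$,
\begin{gather}
\fint_Q\Big|\frac{\phi'}{[\phi']_Q}-\frac{\phi}{[\phi]_Q}\Big|\le C\frac bnk_Q(x),\label{d1}\\
\Big|\log\frac{[\phi']_Q}{[\phi']_\T}-\log\frac{[\phi]_Q}{[\phi]_\T}\Big|\le C\frac bn\widetilde k_z(x),\label{d2}\\
|\lambda'-\lambda|\le C\frac bnL^{-d}\,\frac{\Phi(x)^2}{[\phi]_\T^2}.\label{d3}
\end{gather}
\end{theorem}

\begin{proof}
Let $u=\zeta_x\phi'\in V$ and $S=\sup_{B(x,1)}\phi'$. Normalize so that $[\phi]_\T=1$ and $\int u\phi=\int\phi^2$. Then $\int\phi^2\approx L^d$ and $\Phi^{\pm1}\le CL^{1/8}$.

We first show that $S\le C\Phi(x)$. If a hole is removed, then $\lambda'\le\lambda$. If one is added, the test function $\zeta_x\phi$ gives $\lambda'-\lambda\le C\frac bnL^{-d}\Phi(x)^2$. We also have
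\[
q(u)=(\lambda'-\lambda)\int u^2+\int|\nabla\zeta_x|^2\phi'^2,\qquad\|u-\phi\|_2^2\le CL^2q(u).
\]
After absorption, $q(u)\le\frac Cn(\Phi(x)^2+S^2)$. Apply Theorem \ref{poincare} (i) and \eqref{chain} on the concentric cubes of sides $4,8,\dots,L$ centered at the lattice point nearest to $x$. By \eqref{growth}, the resulting series converges, and $\int_{B(x,3/2)}u\le C\Phi(x)+Cq(u)^{1/2}$. By \eqref{sub},
\[
S\le C\Phi(x)+Cn^{-1/2}S+Cr^dS.
\]
Hence $S\le C\Phi(x)$ and $\|u-\phi\|_2\le CL^{9/8}$. In particular $c(\phi';\T)=1+o(1)$.

Now let $U\in V$ solve \eqref{eq} in $D$. Test this equation with $u$, and the equation for $\phi'$ with $\zeta_xU$. Subtracting, and using Caccioppoli's inequality in $B(x,4r)$, we get
\begin{equation}\label{green}
\begin{aligned}
\Big|\int fu-(\lambda'-\lambda)\int Uu\Big|&=\Big|\int\nabla\zeta_x\cdot(\phi'\nabla U-U\nabla\phi')\Big|\\
&\le C\frac bn\Phi(x)\sup_{B(x,1)}(|U|+|f|).
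\end{aligned}
\end{equation}
The choice $U=\phi$, $f=0$ gives \eqref{d3}.

Next take $f$ and $U$ as in Lemma \ref{dipole}. By \eqref{growth}, the bound of that lemma holds for $\sup_{B(x,1)}|f|$ as well. By \eqref{mom},
\[
\int|U|\phi\le C\sum_{t\ge\ell}t^2(\ell/t)^{1/2}\le C\ell^{1/2}L^{3/2},\qquad\int U^2\le C\sum_{t\ge\ell}[\phi]_{Q_t(z)}^{-2}t^{4-d}\frac\ell t\le CL^{1/4}.
\]
So $|\int Uu|\le C\ell^{1/2}L^{3/2}+CL^{5/4}\le CL^d\Gamma(L)$. Recall that $\Gamma(L)\le C\Gamma(t(x))$, and that $\phi'-u$ is supported in $B(x,2r)$. Thus \eqref{d3} and \eqref{green} yield $|\int f\phi'|\le C\frac bnk_Q(x)$. Taking the supremum over $f$, we find
\begin{equation}\label{d4}
\frac1{[\phi]_Q}\fint_Q|\phi'-c(\phi';Q)\phi|\le C\frac bnk_Q(x).
\end{equation}
Summing over the concentric cubes that contain $Q$ gives
\[
|c(\phi';Q)-c(\phi';\T)|\le C\frac bn\widetilde k_z(x)\le\frac Cn.
\]
This proves \eqref{d2} and shows that $c(\phi';Q)\ge1/2$. Dividing \eqref{d4} by $c(\phi';Q)$ gives \eqref{d1}.
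\end{proof}

\section{Homogenization below the threshold}\label{s5}

For a function of the configuration write $\dd_xF=F(\omega\cup\{x\})-F(\omega)$. Let $\Lambda$ be a median of $\lambda$ for $\tau=1$.

\begin{theorem}\label{regular}
Let $\tau=1$ and $0<\delta\le\delta_0$. If $d=4$, assume that $b\le\beta_0(\delta)$, where $\beta_0(\delta)>0$ is sufficiently small. Then there is $M$ such that $\omega$ is $(\delta,M,K)$-regular with probability $1-o(1)$. Moreover, $L^2(\lambda-\Lambda)\to0$ in probability.
\end{theorem}

\begin{proof}
If $d\ge5$, fix $M$ with $KM^{-1/2}\le\delta$, and let $M'\ge M$ be large. If $d=4$, take $M=M'=2$. Put
\[
\varrho=\beta(M')^{2-d/2}\quad(d\ge5),\qquad\varrho=\beta_0\quad(d=4).
\]
Constants $C$ may depend on $\delta$ and $M$, but not on $M'$ or $\beta_0$. So we may take $\varrho$ as small as we wish. ``Regular'' will mean $(\delta,M,K)$-regular. All estimates below are uniform in $\tau\in[0,1]$.

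\smallskip
\textbf{Step 1: A cutoff.} Let $\mathcal Q$ be the family of cubes of side at least $M'$. It has at most $e^{(d+1)n}$ members. For $\omega$ satisfying \eqref{H}, set
\[
Z=\frac1p\log\sum_{Q\in\mathcal Q}e^{p\osc(Q)},\qquad p=\frac{4(d+1)n}\delta.
\]
Then $\max_{\mathcal Q}\osc\le Z\le\max_{\mathcal Q}\osc+\delta/4$. Let $\chi_0$ equal one for $Z\le\delta/2$ and zero for $Z\ge3\delta/4$, and be linear in $Z$ in between. Put $\chi_0=0$ if \eqref{H} fails, and let $\chi=\chi_0\one_\cA$. By Theorem \ref{small}, any $\omega\in\cA$ with $\max_{\mathcal Q}\osc\le\delta$ is regular. In addition, it satisfies $\osc\le\delta/64$ on all cubes of side $M'$, provided $M'$ is large or $\beta_0$ is small.

Suppose that $\omega$ and $\omega\cup\{x\}$ belong to $\cA$, and that $\chi\neq0$ at one of them. That one is regular. By \eqref{d1}, $|\dd_x\osc(Q)|\le C\varrho/n$ on $\mathcal Q$, so the other one is regular too. We may therefore apply Theorem \ref{onehole} with the kernels of $\omega$. For small $\varrho$ we have $p|\dd_x\osc(Q)|\le1$, and hence
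\[
|\dd_xZ|\le C\frac bn\sum_{Q\in\mathcal Q}\pi_Qk_Q(x),\qquad\pi_Q=e^{p(\osc(Q)-Z)},\qquad\sum_{Q\in\mathcal Q}\pi_Q=1.
\]
By \eqref{k}, each of the functions $F=\chi$ and $F=\chi\osc(Q)$, $Q\in\mathcal Q$, thus satisfies
\begin{equation}\label{grad}
|\dd_xF|\le\alpha_F(x)+2|\dd_x\one_\cA|,\qquad\alpha_F\le\frac{C\varrho}n,\qquad\int\alpha_F^2\le\frac{C\varrho^2}{n^2}
\end{equation}
for all $\omega$, where $\alpha_F=0$ if $\omega$ is not regular. The Poincar\'e inequality \eqref{PI} and Lemma \ref{LD} give $\mathrm{Var}\,\chi=o(1)$.

\smallskip
\textbf{Step 2: Expectations.} For two cubes $Q'$, $Q''$ of side $M'$ let
\[
\xi=\frac{[\phi]_{Q'}-[\phi]_{Q''}}{[\phi]_{Q'}+[\phi]_{Q''}}=\tanh\Big(\frac12\log\frac{[\phi]_{Q'}}{[\phi]_{Q''}}\Big).
\]
The point reflection that exchanges the two centers preserves $\chi$ and the law of $\omega$, and changes the sign of $\xi$. So $\EE\chi\xi=0$. By \eqref{PI}, \eqref{d2}, \eqref{k} and \eqref{grad},
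\[
\EE(\chi\xi)^2\le C\varrho^2+o(1).
\]
Here the first term is needed only for $d=4$.

Tile $Q\in\mathcal Q$ by cubes of side $M'$. When $\chi\ne0$, the Cauchy--Schwarz inequality and \eqref{mom} give $\osc(Q)\le\delta/64+C\langle\xi^2\rangle^{1/2}$, where $\langle\cdot\rangle$ is the average over pairs of tiles. Therefore
\[
\EE\,\chi\osc(Q)\le\delta/64+C\varrho+o(1).
\]

\smallskip
\textbf{Step 3: Continuity in the intensity.} By Step 2, \eqref{grad} and Lemma \ref{maximal}, we can fix $\varrho$ so that, with probability $1-o(1)$,
\[
\chi\max_{\mathcal Q}\osc\le\delta/16.
\]
On this event $\chi\ge1/4$ implies $Z\le\delta/2$, and hence $\chi=1$. Since $\mathrm{Var}\,\chi=o(1)$, the number $\EE\chi$ is within $o(1)$ of the set $[0,1/4]\cup\{1\}$. The same is true of $\EE\chi_0$. The function $\chi_0$ does not depend on $\tau$, so $\EE\chi_0$ is continuous in $\tau$. At $\tau=0$ there are no holes, $\phi$ is constant, and $\EE\chi_0=1$. We conclude that $\PP(\chi=1)\to1$ at $\tau=1$. This is the first assertion.

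Finally, let $X$ be $L^2(\lambda-\Lambda)$ truncated to $[-1,1]$. By \eqref{PI}, \eqref{d3}, \eqref{mom} and \eqref{grad},
\[
\mathrm{Var}(\chi X)\le CL^{4-d}/n+o(1)\to0.
\]
Zero is a median of $X$, so $X\to0$ in probability.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Let $\omega$ be the restriction of the rescaled Poisson process to $Q_L(0)$, regarded as a subset of $\T$. Then $R\Omega_\e=R\Omega\cap D$. Set $\Lambda_\e=R^2\Lambda$. The numbers $R^{-2}\lambda_\e^i-\lambda$ are the eigenvalues of the form $q$ on $H_0^1(R\Omega\cap D)$.

By Theorem \ref{regular}, it suffices to prove the following deterministic claim. Given $k$ and $\gamma$, there is $\delta>0$ such that
\[
|\lambda_\e^k-R^2\lambda-\mu^k|+\dist(\psi_\e^k,E^k)\le\gamma/2
\]
whenever $n$ is large, \eqref{H} holds, and $Q_L(0)$ satisfies \eqref{mom} and $\osc\le\delta$. Note that $K_1$ does not depend on $\delta$.

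Suppose that the claim fails along a sequence with $\delta\to0$ and $n\to\infty$. We may assume that $R/L$ converges. For $w\in C_0^\infty(R\Omega)$ we have $q(\phi w)=\int\phi^2|\nabla w|^2$. Since the rescaled $\phi$ tends to one in $L^2$, the min-max principle gives
\[
\limsup(\lambda_\e^i-R^2\lambda)\le\mu^i\qquad\text{for every }i.
\]
By Theorem \ref{poincare} (ii), a subsequence of $\psi_\e^1,\dots,\psi_\e^k$ converges in $L^2$ to orthonormal functions $\psi^i\in H^1$ with
\[
\int|\nabla\psi^i|^2\le\liminf(\lambda_\e^i-R^2\lambda)\le\mu^i.
\]
These functions vanish outside the Lipschitz domain $\Omega$, so they lie in $H_0^1(\Omega)$. By induction on $i$, equality holds and $\psi^i\in E^i$. This is a contradiction.
\end{proof}

For $d\ge5$ the number $M'$ in the proof of Theorem \ref{regular} can be taken arbitrarily large. Theorem \ref{small} (i) then gives $\Lambda-b\to0$. This is the asymptotic formula for $\Lambda_\e$ stated in the Introduction.

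\section{Concentration above the threshold}\label{s6}

We keep the scaling of Section \ref{s2}, but work in $\R^d$ with $\tau=1$. For a bounded open set $O$, let $\lambda^k(O)$ be the $k$th Dirichlet eigenvalue of $O$ with the holes removed. Write $Y_s(z)=z+(-s,s)^d$.

\begin{lemma}\label{levels}
Let $b\to\beta\in(\beta_c,\infty]$. There are $E_0<E_1$ and $c>0$ such that:
\begin{itemize}
\item[(i)] with probability $1-o(1)$, $\lambda^k(R\Omega)\le E_0$ for all $k\le e^{cn}$;
\item[(ii)] for every fixed $s$ there is $c_s>0$ with $\PP\big(\lambda^1(Y_s(0))\le E_1\big)\le e^{-c_sn}$ for large $n$.
\end{itemize}
\end{lemma}

\begin{proof}
Suppose first that $\beta<\infty$. By Lemma \ref{Jlemma}, there are $u\in C_0^\infty$ with $\|u\|_2=1$, a function $g$ with $I(g)<d$, and a number $E_0$ such that
\[
\int|\nabla u|^2+\beta\int gu^2<E_0<\beta.
\]
We may assume that $c\le g\le1$ and that $g=1$ off the support of $u$.

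For $x\in\omega$ let $w_x$ equal zero on $\overline B(x,r)$ and one outside $B(x,\rho)$, and be harmonic in between. Let $w=\min_xw_x$. If there are at most $Cn$ points near the support of $u$, then $w=1$ on that support outside a set of measure $o(1)$, and
\[
\int|\nabla(uw)|^2\le\int|\nabla u|^2+\frac\beta n\sum_{x\in\omega}u(x)^2+o(1).
\]
Under the Poisson law of intensity $ng$, the Rayleigh quotient of $uw$ is therefore less than $E_0$ with probability $1-o(1)$. Under that law, the logarithm of its density with respect to $\PP$ is $nI(g)+o(n)$ in probability. So the same event has $\PP$-probability at least $e^{-nI(g)-o(n)}$. The domain $R\Omega$ contains $e^{dn-o(n)}$ translates of the support of $u$ at mutual distance greater than $2$. The corresponding events are independent, and (i) follows.

Take any $E_1\in(E_0,\beta)$. We claim that, for some $a_0>0$ and all large $n$, the event $\cA_0(a_0)$ implies $\lambda^1(Y_s(0))>E_1$. If not, apply Lemma \ref{limit} with $a_*=0$ to the normalized ground states, which are uniformly bounded. The limit is a nonzero $u\in H_0^1(Y_s(0))$ with $-\Delta u=(\lambda_*-\beta)u$ and $\lambda_*<\beta$. This is impossible. Now (ii) follows from Lemma \ref{LD}.

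If $\beta=\infty$, then (i) follows by considering balls of unit volume that meet no hole. Part (ii) follows by shrinking the holes until $b=E_0+2$ and taking $E_1=E_0+1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Let $E_2=(E_0+E_1)/2$. Cover $\R^d$ by the boxes $Y_s(z)$, $z\in s\Z^d$. Call such a box \emph{bad} if it meets $R\Omega$ and its first eigenvalue is at most $E_1$. Let $S$ be the union of the bad boxes. Take a subordinate partition of unity with $\sum w_z^2=1$ and $\sum|\nabla w_z|^2\le Cs^{-2}$. For $s$ large and fixed, it shows that
\[
\int|\nabla u|^2\ge E_2\int u^2\qquad\text{for all }u\in H_0^1(R\Omega_\e)\text{ that vanish on }S.
\]
Let $\psi$ be a normalized eigenfunction in $R\Omega_\e$ with eigenvalue at most $E_0$. Take $u=(e^{\kappa\dist(\cdot,S)}-1)\psi$. Then
\[
(E_2-E_0)\int u^2\le\kappa^2\int e^{2\kappa\dist(\cdot,S)}\psi^2\le2\kappa^2\Big(\int u^2+1\Big).
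\]
For small $\kappa$ it follows that
\begin{equation}\label{agmon}
\int_{\{\dist(x,S)\ge n^2\}}\psi^2\le Ce^{-2\kappa n^2}.
\end{equation}
By Lemma \ref{levels} (ii), the $n^2$-neighborhood of $S$ has expected measure at most $Cn^{2d}R^de^{-c_sn}$. Part (i) follows from Markov's inequality and Lemma \ref{levels} (i).

We turn to (ii). Distant boxes are independent. By a union bound, there is $N_0$ such that, with probability $1-o(1)$, no ball of radius $n^3$ meets more than $N_0$ bad boxes. The components of the $(n^2+1)$-neighborhood of $S$ then have diameter $O(n^2)$. Let $\mathcal Y$ be the family of boxes $Y_{n^3}(z)$, $z\in n^3\Z^d$, that meet $R\Omega$. Cutting off the ground state and using \eqref{agmon}, we find that
\[
\min_{O\in\mathcal Y}\lambda^1(O)\le\lambda^1(R\Omega)+e^{-cn^2}
\]
with probability $1-o(1)$.

Suppose that the expansion holds for $k=1,2$, and let $E=R^{-2}\big(\Lambda_\e+(\mu^1+\mu^2)/2\big)$. Since $\mu^1<\mu^2$ and $R^2e^{-cn^2}\to0$, we have
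\begin{equation}\label{contra}
\min_{O\in\mathcal Y}\lambda^1(O)\le E<\lambda^2(R\Omega)
\end{equation}
with probability $1-o(1)$. The events $\{\lambda^1(O)\le E\}$ are decreasing in $\omega$ and have a common probability $\pi$. By the Harris--FKG inequality \cite{LP}, none of them occurs with probability at least $(1-\pi)^{\#\mathcal Y}$. Hence $\pi\,\#\mathcal Y\to\infty$.

A fixed fraction of the boxes in $\mathcal Y$ lie in $R\Omega$ and have mutual distance greater than $2$. By independence, with probability $1-o(1)$, two of them have first eigenvalue at most $E$. Then $\lambda^2(R\Omega)\le E$, which contradicts \eqref{contra}.
\end{proof}

\section*{Appendix}
\renewcommand{\theequation}{A.\arabic{equation}}
\setcounter{equation}{0}
\renewcommand{\thetheorem}{A.\arabic{theorem}}
\setcounter{theorem}{0}

\noindent\textbf{The critical value.}

\begin{lemma}\label{Jlemma}
For $d\ge4$ the function $J$ is positive, finite and continuous on $(0,\infty)$. If $d=4$, then $\beta_c=2\pi/\sqrt3$.
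\end{lemma}

\begin{proof}
In \eqref{J} we may assume that $g\le1$. Then $(1-g)^{d/2}\le(1-g)^2\le2j(g)$. By the H\"older and Sobolev inequalities, $J(a)\le(2a)^{2/d}/S_d$, where $S_d$ is the best constant in $S_d\|u\|_{2^*}^2\le\|\nabla u\|_2^2$. Clearly $J$ is positive and nondecreasing. Convexity of $I$ gives $J(ta)\ge tJ(a)$ for $0<t\le1$. Hence $J$ is continuous.

For $d=4$, take $t^{-1}u(x/t)$ and $g=1-ct^{-2}u(x/t)^2$ in \eqref{J}, and let $t\to\infty$. Then $I(g)\to c^2\|u\|_4^4/2$, while the integral to be maximized equals $c\|u\|_4^4$. Thus $J(4)=\sqrt8/S_4$, and $S_4=8\pi/\sqrt6$.
\end{proof}

\noindent\textbf{Poisson processes.} Let $\omega$ have intensity $\tau n$ with $0\le\tau\le1$.

\begin{lemma}\label{LD}
For $0<a<d+1$ we have $\PP(\cA_z(a)^c)\le e^{-an+o(n)}$, uniformly in $\tau$. Moreover, for large $n$,
\[
\PP(\cA^c)+\tau n\,\EE\int_\T|\dd_x\one_\cA|\,dx\le e^{-cn}.
\]
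\end{lemma}

\begin{proof}
Let $W_z'$ be the unit neighborhood of $W_z$, and $N_z$ the number of points in it. For large $C_0$, outside an event of probability $e^{-(d+1)n}$, the cube $Q_2(z)$ contains at most $C_0n$ points and $N_z\le Cm^dn$.

Given such an $N_z$, place the points one at a time. Call a point \emph{late} if it falls within $4\rho$ of an earlier one. Each point is late with conditional probability at most $Cn\rho^d=C(\log n)^{-1/2}$. The other points are $4\rho$-separated. Hence the number of crowded points in $W_z$ is at most $C$ times the number of late points. The probability of at least $n/(Cm)$ late points is at most
\[
\big(Cm^{d+1}(\log n)^{-1/2}\big)^{n/(Cm)}\le e^{-(d+1)n}.
\]

In each cell of the grid, $\log\EE\exp(tnh^dg_\omega)\le nh^d(e^t-1)$ for all real $t$. By Chernoff's bound, $X=nh^dj(g_\omega)$ satisfies $\PP(X>y)\le2e^{-y}$. Thus $\EE e^{(1-\gamma)X}\le2/\gamma$ for $0<\gamma<1$. The set $W_z$ consists of $o(n)$ independent cells, so $\PP(\int_{W_z}j(g_\omega)>a)\le e^{-an+o(n)}$. This proves the first assertion.

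The event $\cA_z(a)$ depends only on the points in $W_z'$. By the Mecke formula \cite{LP} and H\"older's inequality,
\[
\tau n\,\EE\int|\dd_x\one_{\cA_z(a)}|\,dx\le\EE\big[(n|W_z'|+N_z)\one_{\cA_z(a)^c}\big]\le e^{-an+o(n)}.
\]
Now sum over the $L^d\le Ce^{dn}$ values of $z$, and recall that $a>d$ in the definition of $\cA$.
\end{proof}

Give the points independent uniform labels in $[0,1]$. Let $N$ be the resulting process on $[0,1]\times\T$, let $\sigma=\tau n\,dt\,dx$ be its intensity, and let $\mathcal F_t$ be generated by the points with label less than $t$. The martingale representation theorem \cite{Wu,LP2} states that, for square integrable $F$,
\begin{equation}\label{CO}
F-\EE F=\int\EE[\dd_xF\mid\mathcal F_t]\,d(N-\sigma).
\end{equation}
In particular,
\begin{equation}\label{PI}
\mathrm{Var}\,F\le\tau n\,\EE\int|\dd_xF|^2\,dx.
\end{equation}
The last lemma is a variant of Wu's concentration inequality \cite{Wu} that allows a small error common to all the functions.

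\begin{lemma}\label{maximal}
Let $F_i$, $1\le i\le e^{(d+1)n}$, be bounded functions with $|\dd_xF_i|\le\alpha_i(x)+\alpha(x)$. Suppose that $\alpha_i\le\varrho/n$ and $\int\alpha_i^2\le\varrho^2/n^2$ for all $\omega$, and that $\tau n\,\EE\int\alpha^2\le n^{-3}$. Then
\[
\max_i|F_i-\EE F_i|\le(d+3)\varrho+n^{-1/4}
\]
with probability at least $1-C/n$.
\end{lemma}

\begin{proof}
Split $\dd_xF_i$ into two terms, bounded by $\alpha_i$ and by $\alpha$. By \eqref{CO}, this splits $F_i-\EE F_i$ into stochastic integrals $X_i+X_i'$, with integrands $u_i$ and $u_i'$.

For real $s$ we have $\EE\exp\big(sX_i-\int(e^{su_i}-1-su_i)\,d\sigma\big)\le1$. For $s=\pm n/\varrho$ we have $|su_i|\le1$, so the integral is at most $s^2\int u_i^2\,d\sigma\le n$. Hence
\[
\PP\big(|X_i|>(d+3)\varrho\big)\le2e^{-(d+2)n}.
\]

Let $A=\int\EE[\alpha(x)\mid\mathcal F_t]^2\,d(N+\sigma)$. Then $\EE A\le2n^{-3}$, so $\PP(A>n^{-2})\le2/n$. Since $e^{y-y^2/2}\le1+y+y^2/2$ for all real $y$, the same exponential supermartingale gives $\EE\exp(sX_i'-s^2A/2)\le1$. Hence
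\[
\PP\big(|X_i'|>n^{-1/4},\ A\le n^{-2}\big)\le2e^{-n^{3/2}/2}.
\]
A union bound over $i$ completes the proof.
\end{proof}

\end{document}
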